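\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\FSF}{\mathrm{FSF}}
\newcommand{\WSF}{\mathrm{WSF}}

\begin{document}

\title{A Zero-One Law for Free Spanning Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free uniform spanning forest of any infinite network satisfies the Hewitt--Savage zero-one law, and hence that its number of trees is almost surely constant. On any transitive network, unimodular or not, this number is one or infinity, and every tree has uncountably many ends unless the free and wired forests coincide. We also give a network whose free and wired forests are distinct but not mutually singular. These results answer four questions of Benjamini, Lyons, Peres, and Schramm. We regard a network as a reversible virtual Markov chain. Identifying two vertices then removes one edge from the spanning tree at each level, and the laws of these edges are the marginals of a staircase Markov chain.
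\end{abstract}

\maketitle

\section{Introduction}

The \textit{free} and \textit{wired spanning forests} ($\FSF$ and $\WSF$) of an infinite network are the limits of the random spanning trees of its finite pieces, with the boundary left free or glued to a point. They were introduced by Pemantle \cite{Pem} and studied systematically by Benjamini, Lyons, Peres, and Schramm \cite{BLPS}. Wilson's algorithm reduces many questions about the wired forest to questions about random walk. Much less is known about the free forest.

For instance, the number of trees of the wired forest is almost surely constant \cite[Section~9]{BLPS}, and \cite[Question~15.7]{BLPS} asks whether the same holds for the free forest. Tail triviality, proved in \cite{BLPS}, does not decide this, because adding one edge changes the number of trees. Our first result (Theorem~\ref{thm:ZOL} and Corollary~\ref{cor:constant} below) gives the answer.

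\begin{main}\label{A}
On every infinite network, each event that is invariant under finite permutations of the edges has $\FSF$-probability zero or one. The number of trees of the free forest is almost surely constant.
\end{main}

For transitive networks, \cite[Question~15.6]{BLPS} asks whether this number must be one or infinity, and \cite[Question~15.8]{BLPS} asks whether $\FSF\neq\WSF$ forces every free tree to have infinitely many ends. We answer both (Theorems~\ref{thm:number} and~\ref{thm:ends}).

\begin{main}\label{B}
Let $G$ be an infinite transitive network.
\begin{enumerate}
\item[(i)] The free forest has almost surely one tree, or almost surely infinitely many.
\item[(ii)] If $\FSF\ne\WSF$, then almost surely no tree of the free forest has an isolated end. In particular, every tree has uncountably many ends.
\end{enumerate}
\end{main}

The closest earlier results are those of Hutchcroft and Nachmias \cite{HN} and Tim\'ar \cite{Tim}, who answered these two questions for \textit{unimodular} networks, using the mass-transport principle. In the nonunimodular case, Tang \cite{Tang} analyzed the free forest on several families, including Diestel--Leader and grandparent graphs. Pete and Tim\'ar \cite{PT} showed that it can be disconnected even on graphs roughly isometric to a tree. To our knowledge, the general case of both questions has remained open, as has Question~15.7. Our proofs make no use of mass transport.

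Section~15 of \cite{BLPS} also asks whether $\FSF$ and $\WSF$ are mutually singular whenever they differ. Here the answer is negative (Example~\ref{ex:singular}).

\begin{main}\label{C}
There is a network on which $\FSF$ and $\WSF$ are distinct and not mutually singular.
\end{main}

Our approach resembles Jaffe's work \cite{J} on \textit{virtual Markov chains (VMCs)}, the projective limits of finite chains introduced by Evans and Jaffe \cite{EJ}. The idea there is to observe a single elementary choice at all finite levels at once. What one sees is a \textit{staircase Markov chain (SMC)}, and a zero-one question about the whole object is reduced to the limiting behavior of these staircases, one at a time.

Let us explain the analogous picture for forests. At level $N$ we replace the network by its electrical trace on the vertices $0,\dots,N$, so that voltages do not depend on the level. Our elementary choice is whether a given edge is present. At each level, forcing that edge into the spanning tree displaces exactly one edge, and the laws of the displaced edges are the marginals of an SMC. For a general reversible VMC this staircase can escape to infinity, and the number of trees can then be random. For the free network it is always absorbed, which yields Theorem~\ref{A}. The level-independent voltages also keep distant tree paths apart, which yields Theorem~\ref{B}(i). For Theorem~\ref{B}(ii) we combine the displacement bound with Wilson's algorithm and a local surgery.

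We borrow the elementary theory of SMCs from \cite{J}, but none of its theorems on independence or tails. (The $\sigma$-algebra $\bigcap_N\sigma(X_N,X_{N+1},\ldots)$ considered there contains every event, since each level determines those below it.) Several other ingredients have precedents. The free VMC is the random walk reflected off of infinity of Gwynne and Sung \cite{GS}, who used it to sample the free forest. A coupling of wired forests that differ in at most one edge appears in \cite{LMS}. Our surgery is a form of the update tolerance of \cite{HN} and the weak insertion tolerance of \cite{Tim}. Example~\ref{ex:singular} builds on the discovery of Heicklen and Lyons \cite{HL} that wired forests on trees can tolerate the insertion of an edge.

Section~\ref{sec:background} collects the results that we quote. Section~\ref{sec:staircase} constructs the staircases, and Section~\ref{sec:ZOL} proves the zero-one law. Sections~\ref{sec:number} and~\ref{sec:ends} treat transitive networks. Each of these four sections closes with an example.

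\section{Background}\label{sec:background}

Throughout, $V_N:=\{0,1,\dots,N\}$.

\subsection{Virtual Markov Chains}

A VMC is a sequence of coupled Markov chains $X_N$ on $V_N$ in which $X_N$ is $X_{N+1}$ watched only while it is in $V_N$. (Our chains are recurrent, so we omit the cemetery state of \cite{EJ,J}.) An SMC is an inhomogeneous Markov chain with $S_N\in V_N$ and $S_{N+1}\in\{S_N,N+1\}$.

Suppose that $s_N$, $N\ge N_0$, are probability measures on $V_N$ with $s_{N+1}(a)\le s_N(a)$ for $a\in V_N$. Then they are the marginals of an SMC, namely the one that holds at $a$ with probability $s_{N+1}(a)/s_N(a)$; see \cite[Proposition~3.1]{J}. We say that the SMC is \textit{absorbed} if it is eventually constant. The events $\{S_N=a\}$ decrease for $N\ge a$, so
\begin{equation}\label{eq:absorbed}
\P(S\text{ is absorbed})=\sum_{a}\lim_{N\to\infty}s_N(a).
\end{equation}

\subsection{Spanning Forests}

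A \textit{network} is a connected, locally finite multigraph $G=(V,E)$ with conductances $c(e)>0$. Loops are discarded. We write $c(x)$ for the total conductance at $x$, and $G/\{x,y\}$ for the network with $x$ and $y$ identified. A network is \textit{transitive} if its conductance-preserving automorphisms act transitively on $V$. A \textit{ray} is an infinite simple path, and an \textit{end} of a tree is a class of rays that eventually coincide.

Orient the edges arbitrarily, and put $d\phi(e):=\phi(e^+)-\phi(e^-)$ and $\En(\phi):=\sum_e c(e)\,d\phi(e)^2$. For $x\ne y$, the \textit{voltage} $v_{xy}$ is the unique minimizer of $\En$ among all functions with $\phi(x)=0$ and $\phi(y)=1$. It takes values in $[0,1]$ and is harmonic off $\{x,y\}$. The (free) \textit{resistance} is
\begin{equation}\label{eq:R}
R(x,y):=\frac1{\En(v_{xy})}=\sup_{0<\En(\phi)<\infty}\frac{(\phi(x)-\phi(y))^2}{\En(\phi)}.
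\end{equation}
In particular, $\sqrt R$ is a metric.

The \textit{random spanning tree} of a finite network is chosen with probability proportional to the product of its conductances. For infinite $G$, the laws $\FSF$ and $\WSF$ are the weak limits of the random spanning trees along any exhaustion by finite connected subnetworks, with the exterior deleted or identified to a point, respectively. We denote samples by $F=F_G$ and $W=W_G$ and regard them as subsets of $E$. All of their trees are infinite. We use the following facts; see \cite{BLPS} and \cite[Chapters~4, 6, 9, 10]{LP}.

\begin{enumerate}
\item[(F1)] \textit{Markov property.} Let $D\subset E$ be finite with $\P(F\cap D=\eta)>0$. Given this event, $F\setminus D$ is the free forest of the network obtained by contracting $\eta$ and deleting $D\setminus\eta$.

\item[(F2)] \textit{Transfer current theorem} \cite{BP,BLPS}. For the random spanning tree of a finite network, and for the free forest of an infinite one, distinct edges $e_1,\dots,e_k$ are all present with probability $\det[Y(e_i,e_j)]$, where $Y(e,f):=c(f)R(e^-,e^+)\,dv_{e^-e^+}(f)$. In particular, $e$ is present with probability $c(e)R(e^-,e^+)$.

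\item[(F3)] \textit{Domination} \cite{FM,BLPS}. If $G$ is finite, the random spanning tree of $G/\{x,y\}$ can be coupled as a subset of that of $G$. If $G$ is infinite, there is a coupling with $W\subseteq F$, and $\FSF\ne\WSF$ if and only if there is a nonconstant harmonic function of finite energy.

\item[(F4)] \textit{Wilson's algorithm} \cite{Wil,BLPS}. In a finite network, the tree path from $x$ to $y$ has the law of the loop-erasure of a random walk from $x$ stopped at $y$. In a transient network, $W$ can be sampled by taking the vertices in any order and adding, for each, the loop-erasure of an independent walk from it. The walk is stopped if it hits the forest built so far.

\item[(F5)] \textit{Transitive networks.} If $G$ is infinite and transitive, then $W$ has almost surely one tree or almost surely infinitely many. If also $\FSF\ne\WSF$, then $G$ is nonamenable. In that case the transition operator has norm $\rho<1$ on $\ell^2(V)$, and every tree of $W$ has one end almost surely \cite{LMS}.
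\end{enumerate}

\section{Virtual Networks and Their Staircases}\label{sec:staircase}

Let $G$ be an infinite network, with vertices labeled $0,1,2,\dots$.

\begin{definition}
A \textit{virtual network} over $G$ is a sequence of networks $G_N$ on $V_N$, with energies $\En_N$, such that:
\begin{enumerate}
\item[(i)] $G_N$ consists of the edges of $G$ within $V_N$, called \textit{real}, and a \textit{virtual} edge of conductance $w_N(a,b)\ge0$ for each pair $\{a,b\}\subseteq V_N$ (zero meaning absent);
\item[(ii)] $\En_N(\phi)$ is the minimum of $\En_{N+1}$ over the extensions of $\phi$ to $V_{N+1}$;
\item[(iii)] for each $a$, we have $w_N(a,\cdot)=0$ for all large $N$.
\end{enumerate}
\end{definition}

Condition (ii) says that $G_N$ arises from $G_{N+1}$ by a star-mesh transformation at $N+1$. This only adds conductance between the remaining vertices, so
\begin{equation}\label{eq:monotone}
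w_{N+1}(a,b)\le w_N(a,b)\qquad\text{for }a,b\in V_N.
\end{equation}
It also says that, up to holding steps, the random walks on the $G_N$ are the levels of a reversible VMC.

By (ii), the voltage between $x,y\in V_N$ in $G_{N+1}$ restricts to the voltage in $G_N$ and has the same energy. Thus voltages and resistances do not depend on the level. Let $T_N$ be the random spanning tree of $G_N$. By (F2), the laws of the sets $T_N\cap E$ are consistent under restriction. They therefore define a random subset of $E$, which we call the \textit{forest} of the virtual network.

\begin{lemma}\label{lem:free}
The formula $\En_N(\phi):=\min\{\En(\psi):\psi|_{V_N}=\phi\}$ defines a virtual network. Its voltages and resistances are those of \eqref{eq:R}, and its forest has law $\FSF$.
\end{lemma}

\begin{proof}
The extension of $\phi$ by zero has finite energy, and the finite-energy functions vanishing on $V_N$ form a Hilbert space. So the minimum is attained, by an extension that is linear in $\phi$.

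Subtracting the energy of the edges within $V_N$ leaves a nonnegative quadratic form $Q_N$. It vanishes on constants and satisfies $Q_N(|\phi|)\le Q_N(\phi)$. Taking $\phi=1_a-1_b$ shows that its off-diagonal coefficients are nonpositive. Hence $Q_N(\phi)=\sum_{\{a,b\}}w_N(a,b)(\phi(a)-\phi(b))^2$ with $w_N\ge0$. The resulting network is connected because $\En_N$ vanishes only on constants. If $V_N$ contains $a$ and its neighbors, then $Q_N(1_a)=0$, which gives (iii).

Minimizing in two stages gives (ii) and identifies the voltages and resistances. The last claim then follows from (F2).
\end{proof}

We call this the \textit{free} virtual network.

Now take any virtual network and distinct vertices $x,y$. Let $v$ be its voltage between them and $R$ the corresponding resistance. For $N\ge\max\{x,y\}$, define a probability measure on the edges of $G_N$ by
\[
\nu_N(f):=R\,c_N(f)\,dv(f)^2,
\]
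where $c_N$ denotes conductance in $G_N$. Let $s_N(a)$ be the $\nu_N$-measure of the edges whose larger endpoint is $a$. By \eqref{eq:monotone} we have $s_{N+1}(a)\le s_N(a)$ for $a\in V_N$, so these measures are the marginals of an SMC $S^{xy}$. By (iii) and \eqref{eq:absorbed},
\begin{equation}\label{eq:energy}
\P(S^{xy}\text{ is absorbed})=R\sum_{f\in E}c(f)\,dv(f)^2.
\end{equation}

The networks $G_N/\{x,y\}$ form a virtual network over $G/\{x,y\}$, after relabeling. The staircase describes how the two forests differ.

\begin{proposition}\label{prop:staircase}
The forests $F$ of $\{G_N\}$ and $F'$ of $\{G_N/\{x,y\}\}$ can be coupled so that $F'\subseteq F$, $|F\setminus F'|\le1$, and
\[
\P(|F\setminus F'|=1)=\P(S^{xy}\text{ is absorbed}).
\]
\end{proposition}

\begin{proof}
By (F3), couple the random spanning tree $T_N'$ of $G_N/\{x,y\}$ as a subset of $T_N$. Counting edges shows that $T_N\setminus T_N'$ is a single edge.

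We claim that this edge has law $\nu_N$. Equip the functions on $V_N$, modulo constants, with the inner product $\En_N$. By \eqref{eq:R}, the resistance between the endpoints of $f$ is the squared norm of the functional $\phi\mapsto d\phi(f)$. Identifying $x$ and $y$ restricts this functional to $\{\phi:\phi(x)=\phi(y)\}$, which is the orthogonal complement of $v$. The resistance therefore drops by $dv(f)^2/\En_N(v)=R\,dv(f)^2$. By (F2), $\P(f\in T_N)-\P(f\in T_N')=\nu_N(f)$, as claimed.

Let $(F,F')$ be a subsequential weak limit of $(T_N\cap E,T_N'\cap E)$. The conditions $F'\subseteq F$ and $|F\setminus F'|\le1$ are closed, so they pass to the limit. For each $f\in E$ we have $\P(f\in F\setminus F')=R\,c(f)\,dv(f)^2$. Sum over $f$ and use \eqref{eq:energy}.
\end{proof}

\begin{corollary}\label{cor:one}
For distinct $x,y$, the free forests of $G$ and $G/\{x,y\}$ can be coupled so that the second is the first with exactly one edge removed.
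\end{corollary}

\begin{proof}
If $\{G_N\}$ is the free virtual network of $G$, then $\{G_N/\{x,y\}\}$ is that of $G/\{x,y\}$. By Lemma~\ref{lem:free} and \eqref{eq:R}, the right side of \eqref{eq:energy} equals one.
\end{proof}

\begin{example}
Give the edges of $\mathbb Z$ positive resistances with sum one, and label the vertices so that each $V_N$ is an interval. Close this interval into a cycle of total resistance two by one virtual edge. This virtual network describes a unit resistor joining $-\infty$ to $+\infty$. The resistor dissipates energy, so every staircase escapes with positive probability.

The random spanning tree of a cycle omits one edge, chosen proportionally to resistance. Hence the forest has one tree or two trees, each with probability $1/2$. So Theorem~\ref{A} does not extend to all reversible VMCs.
\end{example}

\section{The Zero-One Law}\label{sec:ZOL}

For $\omega,\omega'\subseteq E$, write $\omega\sim\omega'$ if $\omega\setminus\omega'$ and $\omega'\setminus\omega$ are finite and of equal size. Equivalently, a finite permutation of $E$ carries $\omega$ to $\omega'$. A Borel set $A\subseteq\{0,1\}^E$ is \textit{exchangeable} if it is a union of classes of $\sim$.

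\begin{theorem}\label{thm:ZOL}
On every infinite network, $\P(F\in A)\in\{0,1\}$ for all exchangeable $A$.
\end{theorem}

\begin{proof}
First fix an edge $e$ with endpoints $x,y$. Given $e\in F$, the forest $F$ is distributed as $\{e\}\cup F_{G/\{x,y\}}$, by (F1). In the coupling of Corollary~\ref{cor:one} we have $\{e\}\cup F_{G/\{x,y\}}\sim F_G$. Therefore $\P(F\in A\mid e\in F)=\P(F\in A)$. In other words, on any infinite network, an exchangeable event is independent of the state of any one edge.

Next let $D\subset E$ be finite, let $e\notin D$, and condition on an event $\{F\cap D=\eta\}$ of positive probability. By (F1), $F\setminus D$ is the free forest of an infinite network $H$. The set $\{\omega\subseteq E(H):\eta\cup\omega\in A\}$ is exchangeable for $H$. Either $e$ has become a loop and is surely absent, or the first paragraph applies to $e$ in $H$. In both cases,
\[
\P\big(F\in A\mid F\cap(D\cup\{e\})\big)=\P(F\in A\mid F\cap D).
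\]
By induction on $|D|$, the event $\{F\in A\}$ is independent of $F\cap D$ for every finite $D$. Hence it is independent of itself.
\end{proof}

\begin{corollary}\label{cor:constant}
The number of trees of $F$ is almost surely constant.
\end{corollary}

\begin{proof}
Two forests $\omega\sim\omega'$ arise from $\omega\cap\omega'$ by adding the same finite number of edges, each of which merges two trees. So they have equally many trees. For $k\in\{1,2,\dots,\infty\}$, let $A_k$ be the union of the images, under all finite permutations of $E$, of the set of forests with $k$ trees. Then $A_k$ is exchangeable, and $F\in A_k$ exactly when $F$ has $k$ trees.
\end{proof}

The argument above counts edges in a coupling. A surplus edge need not be visible in a single sample, and this is the source of Theorem~\ref{C}.

\begin{example}\label{ex:singular}
Start with the tree with root $o$ in which every vertex has four children. Give the edges between depths $n-1$ and $n$ conductance $c_n:=2^{-n}+3^{1-n}$, and note that
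\begin{equation}\label{eq:cn}
c_n=3^{-n}+2c_{n+1}.
\end{equation}
Add two new rays $(a_1,a_2,\dots)$ and $(o,b_1,b_2,\dots)$, whose $n$th edges have conductance $100^n$. Join each tree vertex of depth $n\ge1$ to $a_n$ by a \textit{spoke} of conductance $3^{-n}$.

The edge $ob_1$ is a bridge, so it lies in $F$. Both of its sides are transient, so by (F4) it is absent from $W$ with positive probability. Thus $\FSF\ne\WSF$. We now show in three steps that these laws are not mutually singular.

\textit{Step 1: Contracting the rays.} Exhaust the network by the vertices of depth or index at most $N$, with either boundary condition. If an edge $e$ lies in a cut whose other edges have total conductance $s$, then $e$ is absent with probability at most $s/c(e)$, by \eqref{eq:R} and (F2). For the $n$th edges of the two rays we may take $s\le4(4/3)^n$ and $s=6$. So, with probability at least $1/2$, all ray edges of the finite network are present.

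Condition on this event. The first ray is then contracted to a vertex $\dagger$. In the wired case, $o$ and the boundary are also identified with $\dagger$.

\textit{Step 2: Passing to the limit.} For $1\le n\le N$, let $\theta_nc_n$ be the effective conductance from a vertex of depth $n$ to $\dagger$, through its spoke and its descendants. Then
\[
\theta_nc_n=3^{-n}+2c_{n+1}\frac{2\theta_{n+1}}{1+\theta_{n+1}}\qquad(n<N).
\]
By \eqref{eq:cn}, $\theta_n$ lies between $1$ and $2\theta_{n+1}/(1+\theta_{n+1})$. Hence $|\theta_n^{-1}-1|\le\frac12|\theta_{n+1}^{-1}-1|$. Under either boundary condition, $\theta_N^{-1}\le3^Nc_N=(3/2)^N+3$. So $\theta_n\to1$ as $N\to\infty$, for each $n$.

Let $D_n$ consist of the tree edges down to depth $n$ and the spokes at depths less than $n$. Let $H_n$ be $D_n$ together with a \textit{terminal} edge of conductance $c_n$ from each vertex of depth $n$ to $\dagger$. Replacing a two-terminal subnetwork by its effective conductance does not affect the law of the other edges, by (F2). Thus the conditioned free and wired laws converge to limits $\mu^f$ and $\mu^w$, whose marginals on $D_n$ are those of the random spanning trees of $H_n$ and $H_n/\{o,\dagger\}$. Under both limits the two rays are present. By Step~1,
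\[
\FSF\ge\tfrac12\mu^f\qquad\text{and}\qquad\WSF\ge\tfrac12\mu^w.
\]

\textit{Step 3: The likelihood ratio.} Let $\omega\subseteq D_n$ have positive $\mu^w$-probability, and let $Z_n$ be the number of vertices of depth $n$ that $\omega$ joins to $o$. Each spanning tree of $H_n$ restricting to $\omega$ arises uniquely from such a tree of $H_n/\{o,\dagger\}$ by adding one of the corresponding $Z_n$ terminal edges. The ratio of the two partition functions is the effective conductance between $o$ and $\dagger$ in $H_n$, which is $2c_1=3$. Hence
\[
\mu^f(\omega)/\mu^w(\omega)=c_nZ_n/3.
\]

Under $\mu^w$, the four subtrees at $o$ are independent. Each edge from $o$ to a child is present with probability $c_1/(c_1+c_1)=1/2$, and contracting it reproduces this situation one level down. So $(Z_n)$ is a Galton--Watson process with Binomial$(4,1/2)$ offspring. The martingale $2^{-n}Z_n$ is bounded in $L^2$, and $2^nc_n\to1$. Thus the likelihood ratio has a positive limit with positive $\mu^w$-probability. This limit is the density of the absolutely continuous part of $\mu^f$ with respect to $\mu^w$. So $\mu^f$ and $\mu^w$ are not mutually singular, and neither are $\FSF$ and $\WSF$.
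\end{example}

\section{The Number of Trees}\label{sec:number}

Write $x\nleftrightarrow y$ if $x$ and $y$ lie in different trees of $F$. We first show that separated pairs which are far from one another in resistance require many trees. This needs no symmetry.

\begin{proposition}\label{prop:pairs}
Suppose that $F$ has $k<\infty$ trees almost surely. For any vertices $x_1,\dots,x_m$ and distinct vertices $y_1,\dots,y_m$,
\[
\sum_{i=1}^m\P(x_i\nleftrightarrow y_i)\le k-1+2m\sum_{i\ne j}\sqrt{\frac{R(x_i,y_i)}{R(y_i,y_j)}}.
\]
\end{proposition}

\begin{proof}
Let $\delta_{ij}$ denote the square root above. Work at a level $N$ of the free virtual network that contains all the given vertices, and let $\Gamma_i$ be the path from $x_i$ to $y_i$ in $T_N$.

Fix $i\ne j$ and put $v:=v_{y_iy_j}$. By \eqref{eq:R}, $v(x_i)\le\delta_{ij}$. By Lemma~\ref{lem:free}, $v$ is harmonic in $G_N$ off $\{y_i,y_j\}$. By optional stopping, the walk on $G_N$ from $x_i$ reaches $\{v\ge1/2\}$ before $y_i$ with probability at most $2\delta_{ij}$. So, by (F4), $\Gamma_i\subseteq\{v<1/2\}$ except with that probability. In the same way, $\Gamma_j\subseteq\{v>1/2\}$ except with probability at most $2\delta_{ji}$. Therefore the paths $\Gamma_1,\dots,\Gamma_m$ are pairwise disjoint except with probability at most $2\sum_{i\ne j}\delta_{ij}$, at every level.

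Contract the real edges of $T_N$, which leaves a tree. Let $B_N$ be the number of distinct images of the $2m$ given vertices. Let $J_N$ be the number of $i$ for which $x_i$ and $y_i$ have different images. If the $\Gamma_i$ are disjoint, these indices give $J_N$ nonempty edge-disjoint paths in the contracted tree. Their edge sets are linearly independent over $\mathbb F_2$. The boundary map is injective on the edge sets of a tree, and it sends these paths to even subsets of a fixed set of size $B_N$. Hence $J_N\le B_N-1$. Since always $J_N\le m$, we get
\[
\E J_N\le\E B_N-1+2m\sum_{i\ne j}\delta_{ij}.
\]

The real edges of $T_N$ are distributed as the restriction of $F$ to $V_N$. So $\E J_N\to\sum_i\P(x_i\nleftrightarrow y_i)$ and $\lim_N\E B_N\le k$, by bounded convergence.
\end{proof}

The next lemma is the standard martingale estimate for an equivariant harmonic embedding in Hilbert space.

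\begin{lemma}\label{lem:unbounded}
If $G$ is transitive and $\FSF\ne\WSF$, then $R$ is unbounded.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of finite-energy harmonic functions modulo constants. It is nonzero by (F3). Fix a vertex $o$, and let $\Phi(x)\in\mathcal H$ represent the functional $h\mapsto h(x)-h(o)$. Then $\Phi$ is harmonic, and
\[
\|\Phi(x)-\Phi(y)\|^2=\sup_{h\in\mathcal H\setminus\{0\}}\frac{(h(x)-h(y))^2}{\En(h)}\le R(x,y).
\]
The supremum is invariant under automorphisms and is positive for some neighbors $x,y$. So, for a random walk $X$ from $o$, all increments of the martingale $\Phi(X_n)$ have the same second moment $\sigma^2>0$. Hence $\E R(o,X_n)\ge n\sigma^2$.
\end{proof}

\begin{theorem}\label{thm:number}
On an infinite transitive network, $F$ has almost surely one tree or almost surely infinitely many.
\end{theorem}

\begin{proof}
By (F5) we may assume $\FSF\ne\WSF$. By Corollary~\ref{cor:constant}, the number of trees is a constant $k$. Suppose that $k<\infty$, and fix vertices $x,y$ and an integer $m$.

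By Lemma~\ref{lem:unbounded}, there are $y_1,\dots,y_m$ whose pairwise resistances are as large as we wish. Let $x_i$ be the image of $x$ under an automorphism taking $y$ to $y_i$. Proposition~\ref{prop:pairs} then gives $m\,\P(x\nleftrightarrow y)\le k-1$. As $m$ is arbitrary, $\P(x\nleftrightarrow y)=0$. So $k=1$.
\end{proof}

\begin{example}
Without transitivity, every finite $k$ occurs. Take $k$ rays whose $n$th edges have conductance $2^n$, and for each $n$ join their $n$th vertices pairwise by rungs of conductance one. A function of finite energy converges along each ray, and the rungs force the limits to agree. By the maximum principle and (F3), $\FSF=\WSF$. A random walk crosses finitely many rungs, and with high probability it crosses none if it starts far out. So (F4) gives exactly $k$ trees.
\end{example}

\section{The Number of Ends}\label{sec:ends}

In this section $G$ is transitive and $\FSF\ne\WSF$. The plan is as follows. A branch of $F$ with one end agrees, apart from a finite piece, with a tree of $W$. The ray of such a tree repeatedly moves away from everything behind it. Whenever it does so, the free forest has a definite chance to split there into two infinite pieces.

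Let $\kappa$ be the maximum of $c(x)/c(e)$ over vertices $x$ and edges $e$ at $x$. Let $P$ be the transition matrix, which is symmetric, and put $g:=\sum_{k\ge0}P^k$. By (F5), $g$ is a bounded operator on $\ell^2(V)$. Write $h_K(x)$ for the probability that a walk from $x$ ever visits $K$, so that $h_K(x)\le\sum_{z\in K}g(x,z)$.

By (F5), each vertex starts a unique ray in $W$. Let $\mathrm{Past}(z)$ be the set of vertices whose ray contains $z$.

\begin{lemma}\label{lem:past}
Let $\gamma=(\gamma_0,\gamma_1,\dots)$ be the ray in $W$ from a fixed vertex, and let $\varepsilon>0$. Almost surely there is an $m$ such that $h_{\mathrm{Past}(\gamma_n)}(\gamma_{n+1+m})\le\varepsilon$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Start Wilson's algorithm with a walk $X$ from $\gamma_0$, so that $\gamma$ is the loop-erasure of $X$. The time $\ell_n$ of the last visit of $X$ to $\gamma_n$ is strictly increasing in $n$. For $t\ge0$, let $n=n(t)$ be the largest index with $\ell_n<t$. If there is none, set $n=-1$ and $\mathrm{Past}(\gamma_{-1})=\emptyset$. Then $\gamma_0,\dots,\gamma_n$ are visited before time $t$, while $\ell_{n+1+m}\ge t+m$.

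By (F4), given $X$, a vertex $z$ lies in $\mathrm{Past}(\gamma_n)$ with the probability that a walk from $z$ first hits $\gamma$ in $\{\gamma_0,\dots,\gamma_n\}$. This is at most $\sum_{s<t}g(z,X_s)$. Put $U_t:=h_{\mathrm{Past}(\gamma_n)}(\gamma_{n+1+m})$, and let $g^2$ denote the operator square. Then
\begin{align*}
\E U_t&\le\sum_{s<t}\ \sum_{s'\ge t+m}\E\,g^2(X_{s'},X_s)
=\sum_{s<t}\ \sum_{s'\ge t+m}\E\,(P^{s'-s}g^2)(X_s,X_s)\\
&\le\sum_{s<t}\ \sum_{s'\ge t+m}\frac{\rho^{s'-s}}{(1-\rho)^2}\le\frac{\rho^m}{(1-\rho)^4}.
\end{align*}
By Markov's inequality and Fatou's lemma, $U_t\le\varepsilon$ for infinitely many $t$ with probability at least $1-\varepsilon^{-1}\rho^m(1-\rho)^{-4}$. Since $n(t)\to\infty$, letting $m\to\infty$ completes the proof.
\end{proof}

Next we turn two edges of $F\setminus W$ into a splitting.

\begin{lemma}\label{lem:surgery}
Let $H$ be any infinite network, $\tau$ a finite subtree with vertex set $S$, and $*\in S$. Assume that $c(x)\le\kappa c(e)$ for every $x\in S\setminus\{*\}$ and every edge $e$ at $x$. Suppose that, in some coupling $W_H\subseteq F_H$, with probability $q$ at least two edges of $F_H\setminus W_H$ have both endpoints in $S$. Then, with probability at least $q\kappa^{-|S|}$, the forest $F_H$ contains $\tau$ and two disjoint rays that start in $S\setminus\{*\}$ and never return to $S$.
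\end{lemma}

\begin{proof}
Orient the random spanning trees of a free exhaustion of $H$ towards $*$, and take a subsequential weak limit. This gives an orientation of $F_H$ in which $*$ has no outgoing edge and every other vertex has exactly one. Sample $W_H$ from the given coupling, conditionally on $F_H$.

Let $\Psi$ replace the outgoing edge of each $x\in S\setminus\{*\}$ by the edge $\tau_x$ that leads from $x$ towards $*$ in $\tau$. On a finite network, $\Psi$ maps spanning trees to spanning trees. The preimages of a tree $T$ differ from $T$ only in these outgoing edges. So their total weight is at most that of $T$ multiplied by $\prod_xc(x)/c(\tau_x)\le\kappa^{|S|}$. Since $\Psi$ is continuous, the law of the edge set $\Psi(F_H)$ is at most $\kappa^{|S|}$ times the law of $F_H$. It therefore suffices to find the two rays in $\Psi(F_H)$ on the event of probability $q$.

Let $z_1,z_2\in S$ be the tails of two edges of $F_H\setminus W_H$; they are distinct. A simple path in $W_H$ from $z_i$ does not use the outgoing edge of $z_i$. By induction along the path, all of its edges point towards $z_i$. Such a path avoids $*$, which has no outgoing edge. It also avoids $z_{3-i}$, whose outgoing edge is not in $W_H$.

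Thus $z_1$ and $z_2$ lie in different trees of $W_H$. These trees are infinite, so they contain disjoint rays from $z_1$ and $z_2$. Keep the part of each ray from its last visit to $S$ onwards. Its edges are outgoing edges of vertices outside $S$, so $\Psi$ preserves them.
\end{proof}

We now fix some constants. By (F3), the numbers $\P(f\in F)-\P(f\in W)$ are nonnegative, and they are positive on some orbit of edges. This orbit is infinite. So we can choose $r$ such that their sum over the edges within a ball of radius $r$ is at least $4$. Let $L$ and $L'$ be the numbers of edges and vertices in such a ball, and put $\varepsilon:=\kappa^{-r-1}/(2L)$.

Fix an edge $e$ with endpoints $u$ and $o$. When $e\in F$, let $B$ be the component of $o$ in $F\setminus\{e\}$.

\begin{definition}
A \textit{stem} is a triple $(K,t,f)$, where $K$ is a finite set of vertices containing $o$ but not $u$, $t$ is a spanning tree of $K$, and $f$ is an edge from $K$ to a vertex $b\notin K\cup\{u\}$. The stem \textit{occurs} if the set of edges of $F$ touching $K$ is exactly $t\cup\{e,f\}$. It is \textit{$m$-good} if some path of at most $m$ edges, avoiding $K\cup\{u\}$, leads from $b$ to a vertex $x$ with $h_K(x)\le\varepsilon$.
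\end{definition}

\begin{proposition}\label{prop:stems}
For every $m$, almost surely only finitely many $m$-good stems occur.
\end{proposition}

\begin{proof}
Fix an $m$-good stem that occurs with positive probability, and choose a path and a vertex $x$ as in the definition. Let $H$ be obtained from $G/\{u,b\}$ by deleting the vertices of $K$, and call the identified vertex $*$. By (F1), given that the stem occurs, the edges of $F$ not touching $K$ form the free forest of $H$.

Let $\Lambda$ be the ball of radius $r$ about $x$ in $G$. Let $Z$ consist of $K$ and its neighbors, so that $u,b\in Z$. Every step of the walk has probability at least $1/\kappa$, so
\begin{equation}\label{eq:far}
h_Z(y)\le\kappa^{r+1}h_K(x)\le\frac1{2L}\qquad\text{for }y\in\Lambda.
\end{equation}
In particular, $\Lambda$ is disjoint from $Z$. Walks on $G$ and $H$ agree until they hit $Z$, so $H$ is transient.

Write $|\omega|_\Lambda$ for the number of edges of $\omega$ within $\Lambda$. Whether an edge lies in the wired forest is decided by the first two walks of Wilson's algorithm, if they start at its endpoints. By \eqref{eq:far}, for each of the $L$ edges within $\Lambda$, the probabilities in $G$ and $H$ differ by at most $1/L$. Hence
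\[
\E|W_H|_\Lambda\le\E|W_G|_\Lambda+1.
\]
On the other hand, resistances in $H$ are at least those in $G/\{u,b\}$, by \eqref{eq:R}. So (F2) and Corollary~\ref{cor:one} give
\[
\E|F_H|_\Lambda\ge\E|F_{G/\{u,b\}}|_\Lambda\ge\E|F_G|_\Lambda-1.
\]
By the choice of $r$, a coupling $W_H\subseteq F_H$ satisfies $\E|F_H\setminus W_H|_\Lambda\ge2$. This count never exceeds $L$, so it is at least two with probability at least $1/L$.

Let $\tau$ be a spanning tree of the union of $\Lambda$ and the chosen path. Its vertex set $S$ avoids $K\cup\{u\}$ and has size at most $M:=m+L'$. Say that the stem \textit{splits} if it occurs and $F$ contains $\tau$ together with two disjoint rays that start in $S$ and afterwards avoid $S\cup K\cup\{u\}$. Lemma~\ref{lem:surgery} gives
\begin{equation}\label{eq:split}
\P(\text{the stem occurs})\le L\kappa^M\,\P(\text{the stem splits}).
\end{equation}

We claim that at most $M$ of the $m$-good stems split in any one configuration. If some stem splits, then $B$ is infinite. The edges that lie on every ray of $B$ from $o$ then form a path from $o$, which we call the \textit{trunk}. If $(K,t,f)$ occurs, then $f$ lies on the trunk. Moreover, $f$ determines the stem, because $(K,t)$ is the component of $o$ in $B\setminus\{f\}$. If the stem splits, then two rays from $o$ separate within $\tau$. So the trunk is finite and $f$ is one of its last $M$ edges. This proves the claim.

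Summing \eqref{eq:split} shows that the expected number of $m$-good stems that occur is at most $ML\kappa^M$.
\end{proof}

\begin{theorem}\label{thm:ends}
If $G$ is transitive and $\FSF\ne\WSF$, then almost surely no tree of $F$ has an isolated end, and every tree of $F$ has uncountably many ends.
\end{theorem}

\begin{proof}
The ends of an infinite locally finite tree form a nonempty compact metric space, which is uncountable if it has no isolated point. If there is an isolated end, then removing some edge leaves a component with exactly one end. So it suffices to show, for fixed $e$ and $o$, that the event that $e\in F$ and $B$ has exactly one end has probability zero.

Couple $W\subseteq F$ and work on this event. Let $\beta$ be the ray of $B$ from $o$. Every edge of $B$ off $\beta$ cuts a finite piece from $F$. Since the trees of $W$ are infinite, all these edges lie in $W$. Likewise, two edges of $\beta$ enclose a finite piece of $F$, so at most one edge of $\beta$ is missing from $W$. Hence some tail $\gamma$ of $\beta$ is a ray of $W$.

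Let $f_n$ be the edge of $\gamma$ from $\gamma_n$ to $\gamma_{n+1}$, and let $(K_n,t_n)$ be the finite component of $o$ in $B\setminus\{f_n\}$. The stems $(K_n,t_n,f_n)$ are distinct and all occur, and
\[
K_n\subseteq K_0\cup\mathrm{Past}(\gamma_n).
\]
Lemma~\ref{lem:past} holds simultaneously for all starting vertices. So, almost surely, there is an $m$ with $h_{\mathrm{Past}(\gamma_n)}(\gamma_{n+1+m})\le\varepsilon/2$ for infinitely many $n$. Also $h_{K_0}(\gamma_j)\to0$ as $j\to\infty$, because $K_0$ is finite and $g(\cdot,z)\in\ell^2(V)$ for each $z$. The path $\gamma_{n+1},\dots,\gamma_{n+1+m}$ avoids $K_n\cup\{u\}$. Therefore infinitely many of these stems are $m$-good. By Proposition~\ref{prop:stems}, applied to every $m$, this has probability zero.
\end{proof}

\begin{example}
Let $G$ be the Cartesian product of a grandparent graph with a finite connected transitive graph. Then $G$ is transitive and nonunimodular, so the results of \cite{HN,Tim} do not apply. It has two disjoint transient parts separated by a finite set, hence a nonconstant harmonic function of finite energy. By Theorem~\ref{B}, its free forest is connected or has infinitely many trees, and each tree has uncountably many ends.
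\end{example}

\end{document}
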